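\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\mfk}{\mathfrak{k}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mft}{\mathfrak{t}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\hs}{\widehat\sigma}

\numberwithin{equation}{section}

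\begin{document}

\title[A Local Formula for the Basic Index]{A Local Formula for the Basic Index of Riemannian Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A transversely elliptic operator on a compact manifold with a Riemannian foliation has a finite index on basic sections. In 1990 El Kacimi-Alaoui asked for a formula of Atiyah--Singer type for this number. We give one, for operators of any order and without assumptions on the foliation: the index is a finite sum of integrals of characteristic forms over isotropy strata, and no spectral invariants enter. A local formula was known for Dirac operators on Killing foliations, where only closed leaves contribute. In general the non-closed leaves contribute as well, through Euler forms of the structural algebra.
The proof follows Goertsches and T\"oben in regarding Molino's structural algebra as a transverse action at whose isotropy strata one can localize. We localize the symbol along a transverse field obtained from a moment map of this action. Such a field exists even if the algebra is non-abelian or has monodromy.
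\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}
Let $\F$ be a Riemannian foliation of a compact manifold $M$. A differential operator $D$ that acts on basic sections and is elliptic transversely to the leaves may be thought of as an elliptic operator on the leaf space. El Kacimi-Alaoui proved that it has a finite index $\ind_bD$, and he posed the problem of computing this number by a formula of Atiyah--Singer type \cite[Probl\`eme 2.8.9]{ElK}. In this paper we solve the problem for all Riemannian foliations and for operators of any order.

If all leaves are closed, then the leaf space is an orbifold and Kawasaki's theorem \cite{Kaw} applies. The irrational Hopf flow on $S^3$ shows what changes otherwise. Its space of leaf closures is an interval whose end points are the two closed leaves. The transverse Dolbeault operator on the $k$-th power of the normal bundle has index $1$ for $k\geq0$ and index $-1$ for $k<0$. This is not polynomial in $k$, so a formula has to count weights at the singular leaf closures besides integrating curvature.

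El Kacimi-Alaoui identified $\ind_bD$ with a multiplicity in the index of a transversally elliptic operator in the sense of Atiyah \cite{Atiyah}. The character of such an index is a distribution on a compact group, whose germs were computed by Berline, Paradan and Vergne \cite{BV,PV}; see \cite{DPV} for the passage to multiplicities in the case of a torus. Br\"uning, Kamber and Richardson \cite{BKR1,BKR2} expressed the basic index of a Dirac-type operator through a desingularization and eta invariants of operators on normal spheres. A local formula was found by Gorokhovsky and Lott \cite{GL} for Dirac-type operators when the Molino sheaf is abelian and constant, i.e., for Killing foliations. It is an integral over the deepest stratum of the space of leaf closures. To our knowledge no local formula was known beyond this case. Example \ref{ex:quaternion} shows that a general one cannot be supported on the closed leaves.

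Our starting point is the approach of Goertsches and T\"oben \cite{GT}. They regard the structural algebra of a Killing foliation as a transverse action, identify its isotropy algebras by means of the connection form with those of a compact group acting on Molino's manifold $W$, and localize equivariant basic cohomology to the closed leaves. To localize an index in the same way one would use a generic element of the structural algebra. In general no such element exists globally. We will see that the connection form provides a substitute.

To state the results we lift $\F$ to a bundle of flags over $M$ (Section \ref{sec:torus}). The space of leaf closures then becomes the orbit space of a torus $T$ acting on a compact manifold $W$, and the structural algebra becomes a vector bundle $\mfg$ over $W$ that contains the isotropy algebras. For each isotropy algebra $\mfh$, with subtorus $H$, the stratum $W_\mfh$ carries the bundle $L=\mfg^H/\mfh$. A generic vector $\xi\in\mft$ determines a section $\bar s_\xi$ of $L$ with compact zero set, and a complex structure on the normal bundle $Q$ of the stratum. Let $\hs_\mfh$ be the $H$-invariant part of the product of the lifted symbol with $(-1)^{\rk Q}\det Q\otimes\Sym(Q\oplus Q)$. Our main result is (Theorem \ref{thm:formula})

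\begin{thmintro}\label{intro:formula}
For every transversely elliptic basic operator $D$ on a compact manifold with a Riemannian foliation,
$$
\ind_bD=\sum_{\mfh}\ \sum_{t\in T/H}\ \int_{B^t_\mfh}(-1)^{\frac{d(d+1)}2}\,\pi_*\ch_t(\hs_\mfh)\wedge e(L^t,\bar s_\xi)\wedge\frac{\Td(TB^t_\mfh\otimes\CC)}{\ch_t\lambda_{-1}(R_t\otimes\CC)}.
$$
Here $B^t_\mfh=(W_\mfh)^t/T$ is an orbifold of dimension $d$, $R_t$ is the normal bundle of $(W_\mfh)^t$ in $W_\mfh$, $\pi_*$ is integration over the transverse tangent directions, and $e(L^t,\bar s_\xi)$ is the compactly supported Euler form defined by $\bar s_\xi$. Both sums are finite.
\end{thmintro}

The integrands are computed pointwise from the transverse geometry, the symbol and $\xi$. The individual terms depend on $\xi$, while their sum does not. We make no claim about pointwise limits of heat kernels. For Killing foliations another choice removes the Euler forms (Theorem \ref{thm:killing}):

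\begin{thmintro}\label{intro:killing}
If $\F$ is a Killing foliation and $D$ acts between bundles associated to the transverse frame bundle, then $\ind_bD$ is the sum of the Kawasaki indices of the symbols $\hs$ over the orbifolds of closed leaves of the flag bundle.
\end{thmintro}

The proofs have two ingredients. An invariant section $s$ of $\mfg$ defines a transverse field $v$ tangent to the leaf closures, and at a zero of $v$ its value lies in the isotropy algebra. We call $s$ \emph{admissible} if these values are locally constant on the zero set and act invertibly on the normal spaces of the strata. The first ingredient is a localization theorem (Theorem \ref{thm:local}).

\begin{thmintro}\label{intro:local}
For every admissible section, $\ind_bD$ is a sum of indices of elliptic symbols on orbifolds, supported on the zero set of $v$.
\end{thmintro}

The zero set of an arbitrary section runs from one stratum into another, so it is not clear that admissible sections exist. The second ingredient, and the main new point, is (Theorem \ref{thm:moment})

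\begin{thmintro}\label{intro:moment}
For $\xi\in\mft$ outside finitely many proper subspaces, the section of $\mfg$ dual to the $\xi$-component of the connection form is admissible.
\end{thmintro}

Deforming a symbol along a vector field tangent to the orbits goes back to Atiyah \cite{Atiyah}. The proof of Theorem \ref{intro:local} is modelled on Paradan's $K$-theoretic form \cite{Paradan} of Witten's localization \cite{Witten}; see also \cite{Braverman}, and \cite{LLSS} for its use with Hamiltonian actions on Riemannian foliations. The section in Theorem \ref{intro:moment} is an analogue, for the structural algebra, of an abstract moment map in the sense of \cite{GGK}.

In Section \ref{sec:operators} we define basic operators. Section \ref{sec:torus} translates the index problem into one for a torus action and describes the structural bundle. Theorem \ref{intro:moment} is proved in Section \ref{sec:moment} and Theorem \ref{intro:local} in Section \ref{sec:local}. In Section \ref{sec:formula} we deduce Theorems \ref{intro:formula} and \ref{intro:killing} and give examples. The results on transversally elliptic symbols that we use, together with our sign conventions, are stated in Appendix \ref{app}.

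\section{Basic operators}\label{sec:operators}
Throughout, $M$ is a compact connected manifold and $\F$ is a Riemannian foliation of codimension $q\geq1$. The normal bundle $\nu=TM/T\F$ carries the transverse metric and its Levi-Civita connection. Euclidean bundles are identified with their duals.

A \emph{Hermitian foliated bundle} is a Hermitian bundle $E\to M$ with a unitary connection $\nabla$ whose curvature vanishes whenever one argument is tangent to $\F$. A section is \emph{basic} if it is parallel along the leaves. If $f$ is basic, then $\nabla^jf$ is a basic section of $\nu^{\otimes j}\otimes E$.

\begin{defn}
A \emph{basic operator} of order $m\geq1$ between Hermitian foliated bundles $E^+$ and $E^-$ is an operator $D=\sum_{j\leq m}a_j\circ\nabla^j$ on basic sections, where $a_j$ is a basic section of $\Hom(\nu^{\otimes j}\otimes E^+,E^-)$. Its \emph{symbol} is $\sigma(u)=i^ma_m(u^{\otimes m})$, $u\in\nu$. We call $D$ \emph{transversely elliptic} if $\sigma(u)$ is invertible for $u\neq0$. The \emph{basic index} $\ind_bD$ is $\dim\ker D-\dim\operatorname{coker}D$, taken on smooth basic sections.
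\end{defn}

This is the class of operators of \cite{ElK}. We fix a transversely elliptic $D$ for the rest of the paper.

If a compact Lie group $G$ acts on a manifold $Z$, then $T^*_GZ$ is the set of covectors that annihilate the orbits. A class $\gamma\in K_G(T^*_GZ)$ has an index $\ind_G\gamma$, a virtual representation with finite multiplicities. We write $\ind^G\gamma$ for the multiplicity of the trivial representation. The labels (I1)--(I5) refer to Appendix \ref{app}.

\section{Reduction to a torus action}\label{sec:torus}
\subsection{The Molino bundle}
Choose a compact Lie group $K_0$ and a principal $K_0$-bundle $P_0\to M$ with a connection $\omega$, such that the curvature vanishes on vectors tangent to $\F$ and such that $\nu$ and $E^\pm$, with their metrics and connections, are associated to $P_0$. The fibre product of the three frame bundles will always do.

The horizontal lift of $\F$ is a foliation $\E_0$ of $P_0$. The $\RR^q$-valued solder form and $\omega$ are basic for $\E_0$, and they trivialize its normal bundle by transverse fields, with fibre $\RR^q\oplus\mfk_0$. By Molino's theory of transversely parallelizable foliations \cite[Chapter 4]{Molino}, the leaf closures of $\E_0$ are the fibres of a fibration $P_0\to W_0$ over a compact $K_0$-manifold. Basic functions on $P_0$ are the same as smooth functions on $W_0$, and transverse fields project to $W_0$. In particular the horizontal field belonging to $u\in\RR^q$ projects to a vector field $b_0(u)$. We obtain an equivariant bundle map
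$$
b_0:W_0\times\RR^q\to TW_0
$$
whose image spans $TW_0$ together with the tangent spaces of the orbits. We turn right actions into left actions by $k\cdot w=wk^{-1}$.

The symbol $\sigma$ is an equivariant basic function on $P_0$, so it descends to a symbol on $W_0\times\RR^q$. The following is El Kacimi-Alaoui's reduction \cite{ElK}.

\begin{prop}\label{prop:reduction}
The basic index is finite, and $\ind_bD=\ind^{K_0}[\sigma\circ b_0^*]$.
\end{prop}
\begin{proof}
Basic sections of $E^\pm$ are equivariant functions on $W_0$ with values in the typical fibres. In these terms $(\nabla^jf)(u_1,\ldots,u_j)=b_0(u_1)\cdots b_0(u_j)f$, and the $a_j$ are equivariant functions on $W_0$. Hence $D$ is the restriction to invariant sections of an equivariant differential operator $\widetilde D$ on $W_0$ with symbol $\sigma\circ b_0^*$. Since $b_0^*$ is injective on $T^*_{K_0}W_0$, this operator is transversally elliptic.

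Let $\Delta\geq0$ be the Casimir operator of $K_0$. The operators $\widetilde D^*\widetilde D+\Delta^m$ and $\widetilde D\widetilde D^*+\Delta^m$ are elliptic, and $\Delta$ vanishes on invariant sections. So the invariant kernels of $\widetilde D$ and $\widetilde D^*$ are finite-dimensional, and the second is a complement of the image of $D$. The difference of their dimensions is $\ind^{K_0}[\sigma\circ b_0^*]$ by definition.
\end{proof}

\subsection{The flag bundle}
Choose a compact connected Lie group $K\supset K_0$, a maximal torus $T\subset K$ and an invariant inner product on $\mfk$, and let $\mfm=\mft^\perp$. Put
$$
P=P_0\times_{K_0}K,\qquad M'=P/T,\qquad W=W_0\times_{K_0}K.
$$
The foliation lifts to foliations $\E$ of $P$ and $\F'$ of the \emph{flag bundle} $M'$. The compact manifold $W$ is the space of leaf closures of $\E$, and $W/T$ is that of $\F'$.

Let $N\to W$ be the Euclidean $T$-bundle induced by $\RR^q\oplus\mfm$. On $P$ it agrees with the pull-back of the normal bundle of $\F'$. The map $b_0$ and the left-invariant fields on $K$ induce an equivariant map $b:N\to TW$, and
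\begin{equation}\label{eq:anchor}
N\oplus\mft\to TW,\qquad (v,X)\mapsto b(v)-X_W
\end{equation}
is surjective. Here $X_W$ generates the left action of $X$.

The Dolbeault operator $\bar\partial+\bar\partial^*$ of the flag manifold $K/T$ defines a $T$-equivariant symbol on $\mfm$. Let $\sigma'$ be its product with $\sigma$. This is a $T$-equivariant symbol on $N$, invertible off the zero section.

\begin{prop}\label{prop:torus}
We have $\ind_bD=\ind^T[\sigma'\circ b^*]$.
\end{prop}
\begin{proof}
The equivariant index of the Dolbeault operator of $K/T$ is the trivial representation. By (I3), the product of $\sigma\circ b_0^*$ with its symbol has the same $K_0$-index on $W_0\times K/T$ as $\sigma\circ b_0^*$ has on $W_0$. Now let $K_0\times T$ act on $W_0\times K$. Each factor acts freely, and the two quotients are $W_0\times K/T$ and $W$. The product symbol and $\sigma'\circ b^*$ have the same pull-back to $T^*_{K_0\times T}(W_0\times K)$. Apply (I2) twice and use Proposition \ref{prop:reduction}.
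\end{proof}

\subsection{The structural bundle and the stratification}\label{sec:structural}
The \emph{structural bundle} is the kernel of \eqref{eq:anchor},
$$
\mfg=\{(v,X)\in N\oplus\mft\mid b(v)=X_W\}.
$$
On $P$, the bundle $N\oplus\mft$ is the normal bundle of $\E$, and \eqref{eq:anchor} is the differential of $P\to W$. So $\mfg$ consists of the tangent spaces of the leaf closures modulo those of the leaves, that is, of the values of the local transverse action of the structural algebra of $\E$. For such a value, $v$ is its projection to $M'$ and $X$ is the $\mft$-component of the connection form. The isotropy algebra of $w\in W$ is
\begin{equation}\label{eq:isotropy}
\mft_w=\mfg_w\cap\mft.
\end{equation}
This is the form that the correspondence of isotropy algebras in \cite[Section 4.2]{GT} takes here.

Give $N\oplus\mft$ the product metric, and give $W$ the invariant metric for which the transpose of \eqref{eq:anchor} is isometric. For $\zeta\in T^*_TW$ and $(v,X)\in\mfg$ over the same point we then have
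\begin{equation}\label{eq:orth}
|b^*\zeta|=|\zeta|,\qquad\langle b^*\zeta,v\rangle=\zeta(X_W)=0.
\end{equation}

Only finitely many isotropy algebras $\mfh$ occur. Let $H$ be the subtorus with Lie algebra $\mfh$. The \emph{stratum} $W_\mfh=\{w\mid\mft_w=\mfh\}$ is open in the fixed set $W^H$, and $T/H$ acts on it locally freely. Over the stratum we have orthogonal splittings into $H$-fixed parts and their complements,
$$
N=N^H\oplus N',\qquad TW=TW_\mfh\oplus Q,
$$
and $b$ respects them. Covectors in $Q$ annihilate the orbits. So by \eqref{eq:orth} the map $b^*:Q\to N'$ is isometric, and $bb^*$ is the identity on $Q$. Let $L$ be the orthogonal complement of $\mfh$ in $\mfg^H$.

\begin{lemma}\label{lem:split}
The map $L\oplus T^*_TW_\mfh\to N^H$, $((v,X),\eta)\mapsto v+b^*\eta$, is an isomorphism.
\end{lemma}
\begin{proof}
It is injective by \eqref{eq:isotropy} and \eqref{eq:orth}. Taking $H$-fixed parts in \eqref{eq:anchor} gives $\rk\mfg^H=\rk N^H+\dim T-\dim W_\mfh$. Since $T^*_TW_\mfh$ has rank $\dim W_\mfh-\dim T+\dim\mfh$, the ranks agree.
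\end{proof}

\section{Moment sections}\label{sec:moment}
Let $s=(v,X)$ be a $T$-invariant smooth section of $\mfg$ and let $C(s)$ be the zero set of $v$. For $w\in C(s)$ we have $X(w)\in\mft_w$ by \eqref{eq:isotropy}.

\begin{defn}
The section $s$ is \emph{admissible} if $X$ is locally constant on $C(s)$ and if, for every $w\in C(s)$, the element $X(w)$ acts invertibly on the normal space $Q_w$ of the stratum through $w$.
\end{defn}

Suppose that $s$ is admissible. Near $w\in C(s)$ the zero set of the vector field generated by $X(w)$ is the stratum through $w$, and it contains $C(s)$. So the isotropy algebra is locally constant on $C(s)$ as well. Hence
\begin{equation}\label{eq:pieces}
C(s)=C_1\sqcup\dots\sqcup C_l
\end{equation}
with compact invariant sets $C_j\subset W_{\mfh_j}$ on which $X$ has a constant value $\beta_j\in\mfh_j$.

For $\xi\in\mft$ let $s_\xi$ be the orthogonal projection of $(0,\xi)\in N\oplus\mft$ to $\mfg$. It is dual to the linear form $(v,X)\mapsto\langle\xi,X\rangle$ on $\mfg$, which is the moment map of the transverse action for the $\xi$-component of the curvature of $P\to M'$. We call $s_\xi$ a \emph{moment section}.

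Let $\beta_\mfh$ be the orthogonal projection of $\xi$ to $\mfh$. We say that $\xi$ is \emph{generic} if $\beta_{\mfh'}\neq\beta_\mfh$ for all isotropy algebras $\mfh'\subsetneq\mfh$. This excludes finitely many proper subspaces of $\mft$. For generic $\xi$ we fix $\varepsilon>0$ smaller than all the distances $|\beta_\mfh-\beta_{\mfh'}|$ with $\mfh'\subsetneq\mfh$.

\begin{thm}\label{thm:moment}
Let $\xi$ be generic. Over each stratum $W_\mfh$ the following hold.
\begin{enumerate}
\item $s_\xi=\beta_\mfh+\bar s_\xi$, where $\bar s_\xi$ is a section of $L$.
\item The set $\{w\in W_\mfh\mid|\bar s_\xi(w)|\leq\varepsilon\}$ is compact.
\item $\beta_\mfh$ acts invertibly on $Q$.
\end{enumerate}
In particular $s_\xi$ is admissible, and $C(s_\xi)\cap W_\mfh$ is the zero set of $\bar s_\xi$.
\end{thm}
\begin{proof}
Being invariant, $s_\xi$ takes values in $\mfg^H$ over $W_\mfh$. Since $\mfh\subset\mfg_w$, the component of $s_\xi(w)$ in $\mfh$ equals that of $\xi$. This proves (1).

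The set of $w\in W^H$ with $|s_\xi(w)-\beta_\mfh|\leq\varepsilon$ is compact. If $w\in W^H$ has isotropy algebra $\mfh''\supsetneq\mfh$, then projecting to $\mfh''$ gives
$$
|s_\xi(w)-\beta_\mfh|\geq|\beta_{\mfh''}-\beta_\mfh|>\varepsilon.
$$
So this compact set lies in $W_\mfh$, which proves (2).

Let $\alpha$ be a weight of $\mfh$ on $Q_w$. It is nonzero, and by the slice theorem $\mfh'=\ker\alpha$ is the isotropy algebra of points near $w$. If $\alpha(\beta_\mfh)$ were zero, then $\beta_\mfh\in\mfh'$ and therefore $\beta_\mfh=\beta_{\mfh'}$. This proves (3).

By Lemma \ref{lem:split}, the $N$-component of $s_\xi$ vanishes at a point of $W_\mfh$ exactly if $\bar s_\xi$ does. Thus $C(s_\xi)$ is the disjoint union of finitely many compact sets, one in each stratum, and on the one in $W_\mfh$ we have $s_\xi=\beta_\mfh$.
\end{proof}

\section{Localization of the symbol}\label{sec:local}
Let $s=(v,X)$ be admissible, and consider one of the sets $C_j$ in \eqref{eq:pieces}. We drop the index $j$ from $\mfh_j$ and $\beta_j$. Let $Y\subset W_\mfh$ be an invariant open neighborhood of $C_j$ on which $v$ has no further zeros and $\beta$ acts invertibly on $Q$. Give $Q|_Y$ the invariant complex structure for which the eigenvalues of $\beta$ lie in $i\RR_{>0}$, and let $r$ be its complex rank, a locally constant function.

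The torus $H$ acts trivially on the total space of $N^H$. So the restriction of $\sigma'$ to $N^H$ splits according to the weights of $H$, and we can define
\begin{equation}\label{eq:hat}
\hs=(-1)^r\big[\sigma'|_{N^H}\otimes\det Q\otimes\Sym(Q\oplus Q)\big]^H.
\end{equation}
Here $\Sym$ is the full symmetric algebra, and a minus sign means passing to the adjoint symbol. All weights of $Q$ are positive on $\beta$, so only finitely many symmetric powers contribute. Thus $\hs$ is a $T/H$-equivariant symbol on $N^H|_Y$ between bundles of finite rank, invertible off the zero section. By \eqref{eq:orth}, the symbol
$$
\tau_j(\eta)=\hs(b^*\eta+v),\qquad\eta\in T^*_TY,
$$
is invertible except at the zero covectors over $C_j$. It is therefore an elliptic symbol with compact support on the orbifold $Y/T$. By (I1) its index does not depend on the choice of $Y$.

\begin{thm}\label{thm:local}
For every admissible section, $\ind_bD=\sum_j\ind^{T/H_j}[\tau_j]$.
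\end{thm}

We first bring the symbol into a normal form near $C_j$. Write $T=H\times G$ with a subtorus $G$. As $G$ acts locally freely on $Y$, there is an invariant unitary connection on $Q$ for which the $G$-orbits in $Q$ are horizontal. Using the exponential map we identify a neighborhood $U$ of $C_j$ in $W$ with a disc bundle in $Q|_Y$, and write its points as $w=(y,n)$. The connection splits a covector at $w$ as $\zeta=(\eta,\theta)\in T^*_yY\oplus Q_y$. Since $G$ acts horizontally and $H$ vertically,
\begin{equation}\label{eq:conormal}
T^*_TU=\{(y,n,\eta,\theta)\mid\eta\in T^*_TY,\ \theta\perp\mfh\cdot n\}.
\end{equation}
Radial parallel transport for invariant connections identifies $N|_U$, and the bundles between which $\sigma'$ acts, with pull-backs from $Y$. Consider the two maps from $T^*_TU$ to $N|_Y$ given by
$$
\Psi=b_w^*\zeta+v(w),\qquad\Psi_0=b_y^*\eta+v(y)+b_y^*(\theta+\beta n).
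$$

\begin{lemma}\label{lem:linear}
If $U$ is small enough, then for all $t\in[0,1]$ the map $(1-t)\Psi_0+t\Psi$ vanishes only at the zero covectors over $C_j$.
\end{lemma}
\begin{proof}
Let $\Pi:N_y\to N^H_y\oplus Q_y$ be the identity on $N^H_y$ and $b_y$ on $N'_y$. Then $\Pi\Psi_0=(b_y^*\eta+v(y),\theta+\beta n)$. By \eqref{eq:orth} and \eqref{eq:conormal},
\begin{equation}\label{eq:lower}
|\Pi\Psi_0|^2=|\eta|^2+|v(y)|^2+|\theta|^2+|\beta n|^2.
\end{equation}
The following estimates hold uniformly on a fixed small neighborhood of $C_j$. By smoothness,
$$
b_w^*\zeta-b_y^*(\eta+\theta)=O\big(|n|(|\eta|+|\theta|)\big).
$$
Write $v=v^H+v'$ according to $N_y=N_y^H\oplus N_y'$. The map $n\mapsto v^H(y,n)$ is $H$-invariant, and $Q_y$ has no nonzero invariant covector. So its derivative at $0$ vanishes, and
$$
v^H(w)-v(y)=O(|n|^2).
$$
Finally compare the vertical components of the identity $b_wv(w)=X(w)_W$. On the left we get $b_yv'(w)+O(|n||v(w)|)$. On the right we get $X_\mfh(w)n$, where $X_\mfh$ is the component of $X$ in $\mfh$ for the splitting $T=H\times G$. Hence
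$$
b_yv'(w)-\beta n=O\big(|n|(|v(w)|+|X(w)-\beta|)\big).
$$
On $C_j$ we have $n=0$, $v=0$ and $X=\beta$. The three estimates therefore give
$$
|\Pi(\Psi-\Psi_0)|\leq\kappa\,(|\eta|+|\theta|+|n|),
$$
where $\kappa\to0$ as $U$ shrinks to $C_j$. Since $\beta$ is invertible on $Q$, comparison with \eqref{eq:lower} shows that $|\Pi(\Psi-\Psi_0)|\leq\frac12|\Pi\Psi_0|$ for small $U$. The lemma follows, because \eqref{eq:lower} vanishes only at the zero covectors over $C_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
On $T^*_TW$ we have $|b^*\zeta+tv|^2=|\zeta|^2+t^2|v|^2$ by \eqref{eq:orth}. So $\sigma'(b^*\zeta+tv)$, $t\in[0,1]$, is a homotopy of symbols with support in the zero section, and for $t=1$ the support lies over $C(s)$. By Proposition \ref{prop:torus} and (I1), $\ind_bD$ is the sum over $j$ of the invariant indices of $\sigma'(\Psi)$ on small neighborhoods $U$ of the sets $C_j$.

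Fix $j$. The homotopy $\sigma'_{(y,tn)}(\Psi)$ replaces $\sigma'_w$ by $\sigma'_y$ without changing the zeros of its argument. By Lemma \ref{lem:linear} we may then replace $\Psi$ by $\Psi_0$. By \eqref{eq:lower} and (I1) we may also replace $U$ by the total space of $Q|_Y$.

Consider the symbol
$$
(\eta,\theta)\mapsto\sigma'(b^*\eta+v+b^*\theta)
$$
on the complex vector bundle $T^*_TY\oplus Q\to T^*_TY$. Its support lies in the zero section over $C_j$ and is compact. By the Thom isomorphism \cite{Segal} its class is $\gamma\cdot\lambda_Q$ for a unique $\gamma\in K_T(T^*_TY)$, where $\lambda_Q$ is the Thom class. Restriction to $\theta=0$ gives
\begin{equation}\label{eq:restrict}
[\sigma'(b^*\eta+v)]=\gamma\cdot\lambda_{-1}(Q).
\end{equation}
The symbol $\sigma'(\Psi_0)$ is the pull-back of the one just considered under the map $(y,n,\eta,\theta)\mapsto(y,\eta,\theta+\beta n)$. This map is proper on $T^*_TQ$, because $\theta\perp\beta n$ there. Lemma \ref{lem:bundle} now yields
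$$
\ind^T[\sigma'(\Psi_0)]=\ind^T\big((-1)^r\gamma\otimes\det Q\otimes\Sym Q\big).
$$
The class $\gamma$ has finitely many $H$-weights, and $\lambda_{-1}(Q)\otimes\Sym Q=1$ holds weight by weight. So by \eqref{eq:restrict} we may replace $\gamma$ on the right by $[\sigma'(b^*\eta+v)]\otimes\Sym Q$. As $H$ acts trivially on $Y$, only the $H$-invariant part contributes to $\ind^T$. By \eqref{eq:hat} this part is $[\tau_j]$.
\end{proof}

\section{The index formula}\label{sec:formula}
\subsection{The general case}
Fix a generic $\xi$. By Theorem \ref{thm:moment}, in the construction of Section \ref{sec:local} for $s_\xi$ we may take for $Y$ the whole stratum $W_\mfh$, with $\beta=\beta_\mfh$. Let $\hs_\mfh$ be the resulting symbol \eqref{eq:hat}.

For $t\in T/H$ let $(W_\mfh)^t$ be its fixed set, $R_t$ the normal bundle of this set in $W_\mfh$, and $B^t_\mfh=(W_\mfh)^t/T$ the quotient orbifold. Its dimension $d$ is locally constant. Since $T$ has finitely many isotropy groups on $W$, only finitely many $B^t_\mfh$ are nonempty. By Lemma \ref{lem:split} the $t$-fixed part of $N^H$ descends to the orbifold bundle
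$$
\pi:L^t\oplus T^*B^t_\mfh\to B^t_\mfh.
$$
The twisted Chern character $\ch_t(\hs_\mfh)$ is a class on its total space with compact vertical support. Let $\pi_*\ch_t(\hs_\mfh)$ be a closed form representing the fibre integral. Choose a Thom form $U_L$ of $L^t$ supported in the open disc bundle of radius $\varepsilon$, and put
$$
e(L^t,\bar s_\xi)=\bar s_\xi^{\,*}\,U_L.
$$
This Euler form has compact support by Theorem \ref{thm:moment}(2). No orientability is needed: the two forms take values in the orientation lines of $L^t\oplus T^*B^t_\mfh$ and of $L^t$, so their product can be integrated over $B^t_\mfh$.

\begin{thm}\label{thm:formula}
For every generic $\xi\in\mft$,
$$
\ind_bD=\sum_{\mfh}\ \sum_{t\in T/H}\ \int_{B^t_\mfh}(-1)^{\frac{d(d+1)}2}\,\pi_*\ch_t(\hs_\mfh)\wedge e(L^t,\bar s_\xi)\wedge\frac{\Td(TB^t_\mfh\otimes\CC)}{\ch_t\lambda_{-1}(R_t\otimes\CC)}.
$$
\end{thm}
\begin{proof}
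By Theorems \ref{thm:moment} and \ref{thm:local}, $\ind_bD$ is the sum over $\mfh$ of the indices of the symbols $\eta\mapsto\hs_\mfh(\bar s_\xi,\eta)$ on the orbifolds $W_\mfh/T$. Here we use the identification of Lemma \ref{lem:split}. Apply (I5) to each of them. The term belonging to $t$ is the integral over $T^*B^t_\mfh$ of the Todd quotient times the pull-back of $\ch_t(\hs_\mfh)$ under $\eta\mapsto(\bar s_\xi,\eta)$.

Let $U_B$ be a Thom form of $T^*B^t_\mfh$. By the Thom isomorphism,
$$
\ch_t(\hs_\mfh)=\pi^*\big(\pi_*\ch_t(\hs_\mfh)\big)\wedge U_L\wedge U_B
$$
up to an exact form. Since $\hs_\mfh$ is invertible off the zero section, all these forms, and the primitive, can be chosen with support in the product of the $\varepsilon$-disc bundles. Their pull-backs then have compact support by Theorem \ref{thm:moment}(2). So we may integrate the pull-back of the right hand side, which is $\pi_*\ch_t(\hs_\mfh)\wedge e(L^t,\bar s_\xi)\wedge U_B$.

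Integration over the cotangent fibres removes $U_B$. The sign appears because the orientation $d\zeta_1dx_1\cdots d\zeta_ddx_d$ used in (I5) is $(-1)^{d(d+1)/2}$ times $dx_1\cdots dx_d\,d\zeta_1\cdots d\zeta_d$.
\end{proof}

\begin{rem}
All bundles in the formula inherit metrics and connections from the transverse metric and $\omega$. With these one may use Quillen's form \cite{Quillen} for $\ch_t(\hs_\mfh)$ and the Mathai--Quillen form \cite{MQ}, compressed into the disc bundle, for $U_L$. Each integrand is then determined at a point by $\xi$, $\varepsilon$, the isotropy representations, and finite jets of the transverse metric, the connection, the symbol and the structural algebra. This is the sense in which the formula is local. If $D$ is of Dirac type, then $\hs_\mfh$ is again Clifford multiplication on a graded Clifford module.
\end{rem}

\subsection{Killing foliations}
Let $\F$ be a Killing foliation, i.e., suppose that its Molino sheaf is constant. Its structural algebra $\mfa$ is then abelian. It acts transversely and isometrically on $M$ and freely on the transverse frame bundle, with the leaf closures as orbits \cite[Section 4.1]{GT}. Suppose that $E^\pm$ are associated to the transverse frame bundle, and take this bundle as $P_0$. Then every $Z\in\mfa$ defines an invariant section $s_Z$ of $\mfg$, and $Z\mapsto s_Z(w)$ is an isomorphism $\mfa\to\mfg_w$ for all $w$.

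The closed leaves of $\F'$ correspond to the points with $\mft_w=\mfg_w$. These points form a compact union of strata, on which $L=0$. Choose $Z$ outside the finitely many proper isotropy subalgebras of $\mfa$ on $M'$.

\begin{thm}\label{thm:killing}
The section $s_Z$ is admissible, and $\ind_bD$ is the sum of the Kawasaki indices of the symbols $\hs$ over the compact orbifolds formed by the closed leaves of $\F'$.
\end{thm}
\begin{proof}
Write $s_Z=(v,X)$. Then $v$ is the transverse Killing field of $Z$ on $M'$. By the choice of $Z$, its zero set is the union of the closed leaves. There $X$ is conjugate in $\mfk$ to the covariant derivative $\nabla Z$ on $M$, which is parallel along the zero set of $Z$. A conjugacy class meets $\mft$ in a finite set, so $X$ is locally constant on $C(s_Z)$.

Up to sign, $X(w)$ acts on $N_w$ as the linearization of $v$. For a Killing field, the kernel of the linearization is the tangent space of the zero set, which here is the fixed space $N_w^H$ of $\mfa$. So $X(w)$ is invertible on $N'_w$, and hence on its quotient $Q_w$. Thus $s_Z$ is admissible. Now apply Theorem \ref{thm:local}, in which $Y=C_j$ and $v|_Y=0$.
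\end{proof}

\subsection{Examples}
\begin{ex}\label{ex:hopf}
\normalfont
We evaluate Theorem \ref{thm:formula} for the irrational Hopf flow on $S^3$ and the transverse Dolbeault operator from $\nu^k$ to $\nu^{k+1}$. Take $K_0=K=T=U(1)$ with standard character $\chi$. Then $W$ is a two-sphere, $N=\chi$, and $\sigma(u)$ is multiplication by $u\in\CC$, up to a constant. Let $\xi>0$.

The closed leaves give the two fixed points of $T$. At each of them $Q=\chi$, and the contribution is the constant term of
$$
-(\chi^k-\chi^{k+1})\,\chi\,(1+\chi+\chi^2+\cdots)^2=-\chi^{k+1}(1+\chi+\chi^2+\cdots).
$$
It is $-1$ for $k<0$ and $0$ for $k\geq0$.

Elsewhere $T$ acts freely, and the transverse metric is $d\varphi^2+f(\varphi)^2d\vartheta^2$ on an open interval $B$. In the corresponding orthonormal frame $e_1,e_2$, the line $\mfg=L$ is spanned by $(fe_2,f')$. The component of $\bar s_\xi$ along the unit generator is $\xi f'/\sqrt{f^2+f'^2}$. It passes from $\xi$ to $-\xi$, so $\int_Be(L,\bar s_\xi)=-1$. The Chern character of $\sigma$ has integral $-1$ over $\CC$, and $L\oplus T^*B$ has the opposite orientation $(e_2,e_1)$. Hence $\pi_*\ch(\sigma)=1$. As $d=1$, the open stratum contributes $1$.

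The total is $1$ for $k\geq0$ and $-1$ for $k<0$, as stated in the introduction.
\end{ex}

\begin{ex}\label{ex:quaternion}
\normalfont
Without the Killing assumption the index need not come from closed leaves. Let $\mathcal O$ be an order in an indefinite rational quaternion division algebra, so that $\mathcal O$ is a lattice in $M_2(\RR)$. Let $\Gamma\subset SL_2(\RR)$ be a torsion-free subgroup of finite index in its group of units of norm one. Then $\Sigma=\Gamma\backslash\mathbb H^2$ is a closed surface of genus $g\geq2$, and
$$
M=\Gamma\backslash\big(\mathbb H^2\times M_2(\RR)/\mathcal O\big)
$$
is a torus bundle over $\Sigma$. Foliate its fibres by the translates of the left ideal $I$ of matrices with zero second column. The smallest rational subspace containing $I$ comes from a left ideal of the division algebra, so it is all of $M_2(\RR)$. Hence the leaves are dense in the fibres, and none is closed.

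The normal bundle is the pull-back of $T\Sigma\oplus V$, where $V$ is the flat bundle with fibre $M_2(\RR)/I=\RR^2$. Any metrics on $T\Sigma$ and $V$ make the foliation Riemannian and turn both summands into complex line bundles, with $\deg V=\pm(g-1)$. Consider the transverse Dirac operator of the Clifford module $\Lambda^*(T\Sigma\oplus V)$, with a connection pulled back from $\Sigma$. Basic sections are pulled back from $\Sigma$ too, and on them the operator is the Dolbeault operator of $\Sigma$ twisted by $\CC-V$. Its index is $-\deg V\neq0$. In Theorem \ref{thm:formula} there is only the stratum $\mfh=0$, with $L=V$, and the index is carried by the Euler form.
\end{ex}

\appendix
\section{Some results on transversally elliptic symbols}\label{app}
We use the convention that $-i\partial/\partial x_j$ has symbol $\zeta_j$, and that a group acts on sections by $(kf)(z)=k\,f(k^{-1}z)$. A symbol $E^+\to E^-$ defines a class that restricts to $E^+-E^-$. The Thom class $\lambda_V$ of a Hermitian space or bundle is given by $\theta\wedge+(\theta\wedge)^*:\Lambda^{\rm even}V\to\Lambda^{\rm odd}V$, and it restricts to $\lambda_{-1}(V)$ at $\theta=0$. All groups are compact. For (I1)--(I4) see \cite[Lectures 2, 3, 6 and 8]{Atiyah}, and also \cite[Sections 3 and 5]{Paradan} and \cite{PV}.

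\smallskip
\noindent(I1) \emph{Homotopy and excision.} The index of a transversally elliptic operator depends only on the class of its symbol in $K_G(T^*_GZ)$. It extends to compactly supported classes on noncompact manifolds, additively and compatibly with equivariant open embeddings.

\smallskip
\noindent(I2) \emph{Free actions.} Let $G_1\times G_2$ act on $Z$, with $G_1$ acting freely. Let $\widetilde\gamma$ be the pull-back of $\gamma\in K_{G_2}(T^*_{G_2}(Z/G_1))$. Then for every finite-dimensional representation $V$ of $G_1$,
$$
[\ind_{G_1\times G_2}\widetilde\gamma\otimes V]^{G_1}=\ind_{G_2}\big(\gamma\otimes(Z\times_{G_1}V)\big).
$$

\smallskip
\noindent(I3) \emph{Products.} Let $G_1\times G_2$ act on $Z_1$ and let $G_2$ act on $Z_2$. For $\gamma_1\in K_{G_1\times G_2}(T^*_{G_1}Z_1)$ and $\gamma_2\in K_{G_2}(T^*_{G_2}Z_2)$, the $(G_1\times G_2)$-index of the exterior product is the product of the indices.

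\smallskip
\noindent(I4) \emph{Atiyah's symbol.} Let a torus $H$ act unitarily on $V=\CC^r$, and let $\beta\in\mfh$ have eigenvalues in $i\RR_{>0}$. Let $\mathcal U$ be the centralizer of $H$ in the unitary group. Then $(n,\theta)\mapsto\lambda_V(\theta+\beta n)$ defines a class in $K_{H\times\mathcal U}(T^*_HV)$ with index $(-1)^r\det V\otimes\Sym V$.

The literature differs in the sign of $\beta$. To check ours, take $V=\CC$ and $\beta=i$. The symbol belongs to $-2i(\partial_{\bar z}-z/2)$. This operator has no square integrable kernel, and its cokernel is spanned by the sections $\bar z^ke^{-|z|^2/2}$ of $V$, which have the weights $k+1\geq1$.

\smallskip
\noindent(I5) \emph{The index theorem for orbifolds} (\cite{Kaw}, \cite[Lecture 9]{Atiyah}, \cite{Vergne}). Let a torus $G$ act locally freely on $Y$, and let $\gamma\in K_G(T^*_GY)$. For $t\in G$ let $B^t=Y^t/G$, and let $R_t$ be the normal bundle of $Y^t$. Then
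$$
\ind^G\gamma=\sum_{t\in G}\int_{T^*B^t}\ch_t(\gamma)\,\frac{\Td(TB^t\otimes\CC)}{\ch_t\lambda_{-1}(R_t\otimes\CC)}.
$$
Here $\ch_tE=\sum_zz\,\ch E_z$, where $E_z$ is the $z$-eigenbundle of $t$. The cotangent bundle is oriented by $\sum d\zeta_j\wedge dx_j$, and the integral over each component is divided by the order of its generic isotropy group. The noncompact case reduces to the compact one by (I1), on doubling an invariant compact neighborhood of the support.

\smallskip
The following family version of (I4) is also standard; compare \cite[Section 5]{Paradan}. We include the proof in the form that we need.

\begin{lemma}\label{lem:bundle}
Let a torus $T=H\times G$ act on $Y$, with $H$ acting trivially. Let $Q\to Y$ be a Hermitian $T$-bundle of rank $r$ on which $\beta\in\mfh$ has eigenvalues in $i\RR_{>0}$. Split $T^*Q$ by an invariant unitary connection for which the $G$-orbits are horizontal. Then for $\gamma\in K_T(T^*_TY)$ the class $\gamma(\eta)\cdot\lambda_Q(\theta+\beta n)$ on $T^*_TQ$ has $T$-index
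$$
(-1)^r\ind_T(\gamma\otimes\det Q\otimes\Sym Q).
$$
\end{lemma}
\begin{proof}
We may assume that $Y/T$ is connected. After splitting $\gamma$ into weights, we may also assume that $H$ acts trivially on $\gamma$. Let $V$ be the typical fibre of $Q$ as a representation of $H$, let $\mathcal U$ be as in (I4), and let $F\to Y$ be the principal $\mathcal U$-bundle of $H$-equivariant unitary frames. Then $G\times\mathcal U$ acts on $F$, the group $H\times\mathcal U$ acts on $V$, and $Q=(F\times V)/\mathcal U$.

Pull $\gamma$ back to a class $\widetilde\gamma$ on $T^*_{G\times\mathcal U}F$. The horizontal projection of the connection extends its symbol to $T^*_GF$. With this extension, the pull-back of our class to $F\times V$ is the exterior product of $\widetilde\gamma$ and Atiyah's symbol. By (I3), with $G_1=H$ and $G_2=G\times\mathcal U$, and by (I4), its index is
$$
(-1)^r\ind_{G\times\mathcal U}\widetilde\gamma\otimes\det V\otimes\Sym V.
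$$
Take $\mathcal U$-invariants and apply (I2), on the one hand to $F\times V$, and on the other hand to $F$ for each $H$-weight space of $\det V\otimes\Sym V$.
\end{proof}

\end{document}
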